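\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\ls}{\lesssim}

\begin{document}

\title[Zygmund's conjecture for multiparameter dilations]{Zygmund's conjecture for multiparameter dilations on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 28A15, 30L99, 60G46}
\keywords{Zygmund's conjecture, strong maximal function, multiparameter dilations, mixed norm, Bessel operator, non-tangential convergence}

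\begin{abstract}
We prove that the maximal operator over rectangles in $\R^n$ whose side lengths are monomials in $k$ parameters is of weak type $L(\log L)^{k-1}$, for all $n$ and $k$. This is Zygmund's conjecture for groups of dilations, and the exponent is sharp. The same estimate holds when the sides are polynomials with non-negative coefficients, and when they are $t_1,\dots,t_k,\varphi(t_1,\dots,t_k)$ with an arbitrary increasing $\varphi$. All results hold on products of doubling metric measure spaces. As an application we obtain an endpoint Fatou theorem for multiple Poisson integrals of Bessel operators. The proof rests on a maximal inequality for mixed norms whose order of integration varies with the rectangle.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Background and main results}

The first theorem of multiparameter harmonic analysis is due to Jessen, Marcinkiewicz and Zygmund \cite{JMZ}. It says that the strong maximal operator on $\R^n$, formed with all axis-parallel rectangles, is of weak type $L(\log L)^{n-1}$. C\'ordoba and R. Fefferman \cite{CoF} later found a geometric proof. This operator governs the boundary behaviour of multiple Poisson integrals, and it underlies the theory of product Hardy and BMO spaces; see \cite{ChF}.

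Duong, Li, Wick and Yang \cite{DLWY} carried that theory over to the Bessel operators of Muckenhoupt and Stein \cite{MS}. They characterized the product Hardy spaces by Riesz transforms and by radial and non-tangential maximal functions. For later work on products of stratified groups and of spaces of homogeneous type, see \cite{CFLY,FSH}. In all these papers each factor has a scale of its own.

In many problems there are fewer parameters than factors. The model is a $k$-parameter group of dilations
\begin{equation}\label{dil}
(x_1,\dots,x_n)\mapsto (t^{a_1}x_1,\dots,t^{a_n}x_n),\qquad t\in(0,\infty)^k,
\end{equation}
where $a_i\in\R^k$ and $t^{a}:=\exp(a\cdot\log t)$. Singular integrals and maximal functions adapted to such groups were studied by Ricci and Stein \cite{RS} and by R. Fefferman and Pipher \cite{FP}. The $L^p$ boundedness of the associated rectangular maximal operator follows from the strong maximal theorem. The basic question is what happens near $L^1$.

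Zygmund conjectured that the answer depends only on the number of parameters. Precisely, if the $n$ side lengths are increasing functions of $k$ parameters, then the maximal operator should be of weak type $L(\log L)^{k-1}$. This is classical for $k=1$. Zygmund \cite{Zy} proved it when every side equals one of the parameters, and C\'ordoba \cite{Co} proved it for the sides $s,t,\varphi(s,t)$ in $\R^3$. For arbitrary increasing functions the conjecture is false, as Soria \cite{So} showed; see also Rey \cite{Re}. These counterexamples do not come from dilation groups. To the best of our knowledge, the conjecture has remained open for the groups \eqref{dil}, even for $k=2$.

In this paper we prove the conjecture for the groups \eqref{dil}, for all $n$ and $k$. The argument works on products of doubling spaces, so it includes the Bessel setting of \cite{DLWY}. As a by-product it gives C\'ordoba's theorem in every dimension.

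\subsection{Statement of main results}

For $1\le i\le n$, let $(X_i,d_i,\mu_i)$ be a metric space with a doubling Borel measure, finite and positive on balls. Let $(X,\mu)$ be the product. Given $\phi=(\phi_1,\dots,\phi_n):(0,\infty)^k\to(0,\infty)^n$, we set
\[
\cm_\phi f(x):=\sup_{R\ni x}\frac1{\mu(R)}\int_R|f|\,d\mu .
\]
Here $R$ runs over all products of open balls
\[
R=B(y_1,\phi_1(t))\times\dots\times B(y_n,\phi_n(t)),\qquad y\in X,\quad t\in(0,\infty)^k .
\]
With $\Phi_k(u):=u(1+\log^+u)^{k-1}$, the conjectured inequality is
\begin{equation}\label{Z}
\mu(\{\cm_\phi f>\alpha\})\le C\int_X\Phi_k\Big(\frac{|f|}{\alpha}\Big)\,d\mu,\qquad \alpha>0 .
\end{equation}
Our main result is the following.

\begin{thm}\label{main}
Let $a_1,\dots,a_n\in\R^k$, and suppose that some $b\in\R^k$ satisfies $a_i\cdot b>0$ for all $i$. Let $\phi_i(t)=\psi_i(t^{a_i})$, where the functions $\psi_i:(0,\infty)\to(0,\infty)$ are non-decreasing. Then \eqref{Z} holds, and
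\begin{equation}\label{Lp}
\|\cm_\phi\|_{L^p(X)\to L^p(X)}\le C(p-1)^{-k},\qquad 1<p\le2 .
\end{equation}
The constants depend only on $a_1,\dots,a_n$ and the doubling constants.

If $X=\R^n$ with Lebesgue measure, $\psi_i(s)=s$, and the $a_i$ span $\R^k$, then the exponents in \eqref{Z} and \eqref{Lp} cannot be lowered.
\end{thm}

The hypothesis on $b$ says that the group \eqref{dil} contains a strict contraction, so that its rectangles can shrink to a point. It holds whenever the $a_i$ are non-zero and have non-negative entries. For example, the rectangles with sides $s,t,st,st^2,\dots,st^{n-2}$ are of weak type $L\log L$ in every dimension $n$.

\begin{cor}\label{poly}
Let $\phi_1,\dots,\phi_n$ be non-zero polynomials in $k$ variables with non-negative coefficients. Then \eqref{Z} holds, with a constant depending only on $n$, $k$, the degrees and the doubling constants.
\end{cor}

When $n=k+1$, the last side may be an arbitrary increasing function. For $X=\R^3$ this is the theorem of C\'ordoba.

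\begin{thm}\label{cordoba}
Let $n=k+1$ and $\phi(t)=(t_1,\dots,t_k,\varphi(t))$, where $\varphi$ is positive and non-decreasing in each variable. Then \eqref{Z} holds, with a constant depending only on $k$ and the doubling constants.
\end{thm}

Finally, let $X_i=(0,\infty)$ with $d\mu_i=x^{2\lambda_i}dx$, $\lambda_i>0$. Let $P^{[\lambda]}_s$ be the Poisson semigroup of the Bessel operator $-\frac{d^2}{dx^2}-\frac{2\lambda}x\frac d{dx}$, and put
\begin{align*}
u_f(t,y)&:=\big(P^{[\lambda_1]}_{\phi_1(t)}\otimes\dots\otimes P^{[\lambda_n]}_{\phi_n(t)}\big)f(y),\\
\cn_\phi f(x)&:=\sup\big\{|u_f(t,y)|:\ |y_i-x_i|<\phi_i(t)\text{ for all }i\big\}.
\end{align*}
For $n=k=2$, $\lambda_1=\lambda_2$ and $\phi(t)=t$, this is the maximal function $\cn_P$ of \cite{DLWY}.

\begin{thm}\label{bessel}
Let $\phi$ be as in Theorem \ref{main}, Corollary \ref{poly} or Theorem \ref{cordoba}. Then \eqref{Z} holds with $\cn_\phi$ in place of $\cm_\phi$. If $\int\Phi_k(|f|)\,d\mu<\infty$, then for almost every $x$ we have $u_f(t,y)\to f(x)$ as $\phi(t)\to0$ with $|y_i-x_i|<\phi_i(t)$ for all $i$.
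\end{thm}

\subsection{Structure and main methods of this paper}

In Section \ref{s2} we pass to a finite space of independent bits, and collect elementary facts on sparse families and mixed norms.

The following picture motivates the proof, although it is not used in it. Suppose that $f$ is the indicator of a set obtained by prescribing $m$ binary digits. Each digit determines a hyperplane in the space of $\log t$, and the rectangles on which $f$ has a given average form one level of this arrangement. The arrangement has $O(m^k)$ cells. Since its hyperplanes have only $n$ directions, a single level has $O(m^{k-1})$ cells. This last fact is a form of Lov\'asz's lemma \cite{Lo} and of Clarkson's bound on local minima \cite{Cl}. Our task is to find a substitute for it when $f$ is arbitrary.

To this end we shrink a rectangle $R$ to a point $x$ along a one-parameter subgroup, one bit at a time. We record how much of $\log(f(x)/f_R)$ is gained in each of the $n$ variables, where $f_R$ is the average of $f$. This gives a vector $h^R(x)\in\R^n$. The factorization behind it is known in information theory as causal conditioning \cite{Ma,Kr}. We show that for a sparse family of rectangles these vectors are separated on average, and that they remain so after projection onto the $k$-dimensional parameter space. If all the averages $f_R$ are comparable, the projections lie near a hyperplane. This produces the exponent $k-1$.

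The separation is deduced from a maximal inequality for mixed norms, which is proved in Section \ref{s3} and is the main technical step. In Section \ref{s4} we prove Theorem \ref{main}. Section \ref{s5} contains the remaining proofs. The selection of rectangles, and the slicing used for Theorem \ref{cordoba}, come from \cite{CoF,Co}.

We write $A\ls B$ if $A\le CB$ with a constant independent of the functions, the families of rectangles and the discrete space under consideration. We put $\one:=(1,\dots,1)\in\R^n$. The symbols $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum, and $p'$ is the exponent conjugate to $p$.

\section{Preliminaries}\label{s2}

\subsection{A discrete product space}

Let $D$ be a finite set, whose elements we call \emph{bits}. Each bit $d$ has a \emph{type} $\iota(d)\in\{1,\dots,n\}$ and a \emph{height} $\eta(d)\in\R$. Bits of the same type have distinct heights. We give $\Omega:=\{0,1\}^D$ the uniform probability measure, denoted by $|\cdot|$, and write $x=(x_d)_{d\in D}$ for its points.

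Let $z\in\R^n$. A bit $d$ is \emph{free} at $z$ if $\eta(d)>z_{\iota(d)}$, and \emph{fixed} otherwise. Let $D_z$ be the set of free bits, and let $\E_z$ be the operator that averages over them. A \emph{box} $R$ with \emph{position} $z(R)=z$ is a set obtained by prescribing the values of the bits fixed at $z$. The position is regarded as part of the data. If two boxes with positions $z,z'$ meet, then their intersection is a box with position $z\vee z'$.

The strong maximal function $\cm_Sg:=\sup_{z\in\R^n}\E_z|g|$ is dominated by a composition of $n$ Doob maximal operators. Hence
\begin{equation}\label{doob}
\|\cm_Sg\|_r\le (r')^n\|g\|_r,\qquad 1<r<\infty .
\end{equation}

\begin{lem}\label{transfer}
Let $T\subset\R^n$, and let $\zeta:(0,\infty)^k\to T$ be such that $\zeta_i(t)\le\zeta_i(t')$ implies $\phi_i(t)\ge\phi_i(t')$. Suppose that
\begin{equation}\label{disc}
\Big|\Big\{\sup_{z\in T}\E_zf>1\Big\}\Big|\le C_0\int_\Omega\Phi_k(f)
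\end{equation}
for every discrete space with pairwise distinct heights and every $f>0$ on it. Then \eqref{Z} holds, with $C$ depending only on $C_0$, $n$, $k$ and the doubling constants.
\end{lem}

\begin{proof}
We use the adjacent dyadic systems of Hyt\"onen and Kairema \cite[Theorem 4.1]{HK}; see also \cite[Section 2]{KLPW}. On a doubling space there are finitely many systems, each a sequence of successively finer countable Borel partitions into cubes, indexed by generations $g\in\Z$. Every cube has positive finite measure and finitely many children. There is a non-increasing function $g(r)$ such that every ball $B(y,r)$ satisfies $B(y,r)\subset Q\subset B(y,Cr)$ for a cube $Q$ of generation $g(r)$ in one of the systems. The constant $C$ and the number of systems depend only on the doubling constant. Let $g_i$ be this function for $X_i$.

Since $X$ is separable, $\{\cm_\phi f>\alpha\}$ is a countable union of the defining rectangles. Also $\Phi_k(2u)\ls\Phi_k(u)$. After multiplying $|f|$ by a constant, it therefore suffices to prove
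\begin{equation}\label{finite}
\mu(Q^1\cup\dots\cup Q^L)\le C_0\int_X\Phi_k(f)\,d\mu
\end{equation}
in the following situation. The function $f$ is non-negative. The $Q^l$ are products of cubes, taken from one fixed system in each factor, and $f_{Q^l}>1$. The $i$th factor of $Q^l$ has generation $g_i^l=g_i(\phi_i(t^l))$ for some parameter $t^l$.

Choose integers $g_-\le g_i^l\le g_+$. We may work inside one product of cubes of generation $g_-$, with normalized measure. As $\Phi_k$ is convex, we may also assume that $f$ is constant on products of cubes of generation $g_+$. Each factor is now a finite tree with transition probabilities. Both sides of \eqref{finite}, and the averages $f_{Q^l}$, depend continuously on these probabilities and on $f$. So we may assume that the probabilities are dyadic rationals and that $f>0$.

We generate the step to generation $g$ in the $i$th tree from a separate finite block of fair bits of type $i$. Put $z^l:=\zeta(t^l)$, so that $g_i^l$ is a non-decreasing function of $z_i^l$. Give the bits of the block $(i,g)$ heights in the non-empty open interval
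\[
\Big(\max\{z_i^l:g_i^l<g\},\ \min\{z_i^l:g_i^l\ge g\}\Big),
\]
where $\max\emptyset=-\infty$ and $\min\emptyset=\infty$, choosing all heights distinct. The bits fixed at $z^l$ are then exactly those in the blocks $(i,g)$ with $g\le g_i^l$. Thus, after $f$ is pulled back to $\Omega$, we have $\E_{z^l}f=f_{Q^l}>1$ on the preimage of $Q^l$. Now \eqref{disc} gives \eqref{finite}.
\end{proof}

\subsection{Sparse families}

A finite family $\cR$ of boxes is \emph{sparse} if there are disjoint sets $E_R\subset R$ with $|E_R|\ge|R|/2$.

\begin{lem}\label{sparse}
{\rm(i)} Go through a finite list of boxes in order, and keep a box if at most half of it is covered by the boxes already kept. The resulting family $\cR$ is sparse, with $E_R$ the uncovered part of $R$. The union of the whole list has measure $\ls\sum_{R\in\cR}|R|$.

{\rm(ii)} Let $\cR$ be sparse and $q>2$. Suppose that $\Gamma_R\ge0$ is supported in $R$ and that $\int\Gamma_R^q\ls|R|$. Then, for all $c_R\ge0$,
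\[
\Big\|\sum_{R\in\cR}c_R\Gamma_R\Big\|_2^2\ls\sum_{R\in\cR}c_R^2|R| .
\]
\end{lem}

\begin{proof}
(i) Every box of the list lies in $\{\cm_S\chi_U>1/2\}$, where $U$ is the union of the boxes kept. Apply \eqref{doob}.

(ii) For $g\ge0$, the inequalities of H\"older and Cauchy--Schwarz give
\begin{align*}
\int g\sum_Rc_R\Gamma_R&\ls\sum_Rc_R|R|\big((g^{q'})_R\big)^{1/q'}\\
&\ls\Big(\sum_Rc_R^2|R|\Big)^{1/2}\Big(\sum_R\int_{E_R}\big(\cm_S(g^{q'})\big)^{2/q'}\Big)^{1/2}.
\end{align*}
Since $q'<2$, the last factor is $\ls\|g\|_2$ by \eqref{doob}.
\end{proof}

\subsection{Mixed norms}

Consider a finite product of probability spaces, with an exponent $p_d\in[1,\infty)$ attached to each variable $d$. A linear order $\prec$ on the variables defines a mixed norm $\|\cdot\|_\prec$, as in \cite{BP}: we take the $L^{p_d}$ norm in one variable at a time, from the last variable to the first. Thus \emph{earlier variables are outer variables}. This is a lattice norm, and it does not decrease when an exponent is raised.

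\begin{lem}\label{mink}
Let $\prec$ and $\prec'$ be two orders. Suppose that $p_{d'}\le p_d$ whenever $d\prec d'$ and $d'\prec'd$. Then $\|F\|_\prec\le\|F\|_{\prec'}$.
\end{lem}

\begin{proof}
If the orders differ, then some pair $d\prec d'$ of neighbours for $\prec$ is reversed by $\prec'$. By Minkowski's integral inequality, exchanging these two variables does not decrease the norm. The exchange removes one reversed pair and creates none, so we conclude by induction.
\end{proof}

For $z\in\R^n$, we order the bits by increasing values of $\eta(d)-z_{\iota(d)}$, and break ties by one enumeration of $D$ that is independent of $z$. We denote this order by $\prec_z$. The bits fixed at $z$ form an initial segment. Directly from the definition,
\begin{equation}\label{overtake}
d\prec_zd'\ \text{ and }\ d'\prec_{z+w}d\quad\Longrightarrow\quad w_{\iota(d')}>w_{\iota(d)} .
\end{equation}

Given $p=(p_1,\dots,p_n)$, let $\|F\|_{z,p}$ be the mixed norm over the bits in $D_z$, taken in the order $\prec_z$ with the exponents $p_{\iota(d)}$. It is a function on $\Omega$, constant on each box with position $z$. Repeated use of H\"older's inequality gives
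\begin{equation}\label{holder}
\E_z|FG|\le\|F\|_{z,p}\|G\|_{z,p'} .
\end{equation}

\begin{defn}
A \emph{kernel system at $z$} is a family $(P_d)_{d\in D_z}$ of non-negative functions on $\Omega$ such that $P_d$ depends only on the bits $d'\preceq_zd$ and has mean $1$ in the variable $x_d$.
\end{defn}

In particular, $P_d\le2$.

\section{A maximal inequality for mixed norms}\label{s3}

Fix $1<p_1<\dots<p_n<\infty$, and write $\|\cdot\|_z$ for $\|\cdot\|_{z,p}$. For $1\le j\le n$, let
\[
\cC_j:=\{w\in\R^n:\ 0\le w_1\le\dots\le w_n,\ \ w_i=0\text{ for }i<j\}.
\]

\begin{prop}\label{maximal}
Let $(P_d)$ be a kernel system at $z$, and let $G:=\prod_{d\in D_z}P_d^{1/p_{\iota(d)}}$. If $1\le q<p_j$, then
\[
\E_z\Big(\sup_{w\in\cC_j}\|G\|_{z+w}^q\Big)\le C,
\]
where $C$ depends only on $n$, $p$ and $q$.
\end{prop}

\begin{proof}
We prescribe the bits fixed at $z$ and translate the heights. So we may assume that $z=0$ and that all heights are positive. We use induction on $n$. Step 1 derives the case $j\ge2$ from the case $j=1$ with fewer types. Steps 2 and 3 derive the case $j=1$ from the cases $j\ge2$, and use no earlier case when $n=1$.

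\medskip
{\bf Step 1: the case $j\ge2$.}
We may assume that $p_{j-1}\le q<p_j$. Call a bit \emph{stationary} if its type is less than $j$, and \emph{moving} otherwise. For each stationary $d$, take a new independent variable $\omega_d$, uniform on $[0,1]$. Recursively in the order $\prec_0$, substitute
\[
x_d:=1\ \text{ if }\ \omega_d\le\tfrac12P_d\big|_{x_d=1},\qquad x_d:=0\ \text{ otherwise}.
\]
Given the earlier bits, this $x_d$ has density $P_d$ with respect to a fair bit.

For a moving bit $d$, let $P_d^\omega$ be the result of these substitutions in $P_d$. For each $\omega$, the functions $P_d^\omega$ form a kernel system at $0$ on the space of moving bits. Let $G^\omega$ be the product of the $(P_d^\omega)^{1/p_{\iota(d)}}$ over the moving bits.

Fix $w\in\cC_j$. Every stationary bit $d$ is free at $w$. By \eqref{overtake}, every bit that precedes $d$ for $\prec_0$ still precedes it for $\prec_w$. Therefore neither $P_d$ nor the substitution for $x_d$ involves a bit later than $d$ for $\prec_w$. In computing $\|G\|_w$, we may thus pull the factor $P_d^{1/p_{\iota(d)}}$ out of all the norms in later bits. At the bit $d$ itself we use the identity
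\[
\big\|P_d^{1/p_{\iota(d)}}F\big\|_{L^{p_{\iota(d)}}(x_d)}
=\big\|F(x_d(\omega_d))\big\|_{L^{p_{\iota(d)}}(\omega_d)} .
\]
It follows that $\|G\|_w$ equals the mixed norm of $G^\omega$ in the order $\prec_w$, with $\omega_d$ in the place of each stationary $x_d$.

Raise the exponents of all the $\omega_d$ to $q$. They are still smaller than those of the moving bits, so Lemma \ref{mink} allows us to bring the $\omega_d$ to the front. We obtain
\[
\|G\|_w^q\le\int\|G^\omega\|_w^q\,d\omega,
\]
where the norm on the right involves only the moving bits. Now take the supremum over $w$ and integrate over the moving bits. For each $\omega$, the induction hypothesis applies to the $n-j+1$ types $j,\dots,n$, and gives the required bound.

\medskip
{\bf Step 2: a stopping time for $j=1$.}
Write $\Gamma_w:=\|G\|_w$. For $s\ge0$ the orders $\prec_{s\one}$ and $\prec_0$ coincide, and hence
\[
\Gamma_{s\one}=\prod_{\eta(d)\le s}P_d^{1/p_{\iota(d)}} .
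\]
Since $p_1\le p_i$, the process $\Gamma_{s\one}^{p_1}$ is a non-negative supermartingale starting from $1$. Fix $\alpha>1$. Let $\tau$ be the first $s$ with $\Gamma_{s\one}>\alpha$, and put $\tau=\infty$ if there is none. The finite values of $\tau$ are heights, and at most $n$ bits share a height. Thus
\begin{equation}\label{tau}
|\{\tau<\infty\}|\le\alpha^{-p_1},\qquad \Gamma_{\tau\one}\le2^n\alpha\ \text{ on }\{\tau<\infty\}.
\end{equation}

For $1\le i<n$, put $r_i:=(p_i+p_{i+1})/2$ and
\[
U_i:=\chi_{\{\tau<\infty\}}\sup_{w\in\cC_{i+1}}\Gamma_{\tau\one+w}.
\]
The event $\{\tau=s\}$ and the function $\Gamma_{s\one}$ depend only on the bits fixed at $s\one$. Moreover, $G$ is $\Gamma_{s\one}$ times the product formed from the kernel system $(P_d)_{\eta(d)>s}$ at $s\one$. Applying Step 1 at $s\one$ with $j=i+1$, and then \eqref{tau}, we get
\begin{equation}\label{U}
\int U_i^{r_i}\ls\int_{\{\tau<\infty\}}\Gamma_{\tau\one}^{r_i}\ls\alpha^{r_i-p_1}.
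\end{equation}

In Step 3 we shall prove that
\begin{equation}\label{claim}
\sup_{w\in\cC_1}\Gamma_w\le\alpha+\sum_{i=1}^{n-1}\big(\cm_S(U_i^{p_i})\big)^{1/p_i}\qquad\text{on }\{\tau=\infty\}.
\end{equation}
Since $r_i>p_i$, the estimates \eqref{doob}, \eqref{tau} and \eqref{U} then give
\[
\Big|\Big\{\sup_{w\in\cC_1}\Gamma_w>n\alpha\Big\}\Big|
\ls\alpha^{-p_1}+\sum_{i=1}^{n-1}\alpha^{-r_i}\int U_i^{r_i}\ls\alpha^{-p_1}.
\]
This proves the proposition for $j=1$ and $q<p_1$.

\medskip
{\bf Step 3: proof of \eqref{claim}.}
Fix $w\in\cC_1$, and set
\[
w(s):=w\vee s\one,\qquad Y_s:=\Gamma_{w(s)},\qquad 0\le s\le w_n .
\]
Then $Y_0=\Gamma_w$ and $Y_{w_n}=\Gamma_{w_n\one}$. Neither $Y_s$ nor the event $\{\tau\le s\}$ depends on the bits of $D_w$ with height greater than $s$.

Let $\Sigma$ consist of $0$, $w_n$ and all heights between them. Let $s<s'$ be consecutive points of $\Sigma$. The bits that are free at $w(s)$ and fixed at $w(s')$ are the bits of $D_w$ with height $s'$. Let $\Lambda_{s'}$ denote the mixed norm over these bits, in the order $\prec_{w(s')}$. It is the identity on non-negative functions if there are no such bits.

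The coordinates of $w(s')-w(s)$ are non-increasing in the index. By \eqref{overtake}, in passing from $\prec_{w(s)}$ to $\prec_{w(s')}$ a bit can only overtake bits with a larger exponent. Lemma \ref{mink}, applied to these two orders on $D_{w(s)}$, gives $Y_s\le\Lambda_{s'}Y_{s'}$. Consequently
\[
Y_{s\wedge\tau}\le\Lambda_{s'}Y_{s'\wedge\tau}.
\]
Indeed, on $\{\tau>s\}$ this is the previous inequality, and on $\{\tau\le s\}$ both sides equal $Y_\tau$. Iterating, we find
\begin{equation}\label{stopped}
\Gamma_w\le\Lambda(Y_{w_n\wedge\tau}),
\end{equation}
where $\Lambda$ is the composition of the $\Lambda_{s'}$. It is a mixed norm over the bits of $D_w$ with height at most $w_n$.

Take a point at which $\tau=\infty$, and consider the box with position $w$ that contains it. The event $\{\tau\le w_1\}$ depends only on bits fixed at $w$, so it does not meet this box. On the box we therefore have
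\[
Y_{w_n\wedge\tau}\le\alpha+\sum_{i=1}^{n-1}Z_i,\qquad Z_i:=\chi_{\{w_i<\tau\le w_{i+1}\}}Y_\tau .
\]
If $w_i<\tau\le w_{i+1}$, then $w(\tau)-\tau\one\in\cC_{i+1}$. Hence $Z_i\le U_i$. Among the bits of $D_w$, the function $Z_i$ depends only on those of height at most $w_{i+1}$, and all of these have type at most $i$. It follows that
\[
\Lambda Z_i\le\big(\E_wZ_i^{p_i}\big)^{1/p_i}\le\big(\cm_S(U_i^{p_i})\big)^{1/p_i}.
\]
Together with \eqref{stopped} and the triangle inequality for $\Lambda$, this proves \eqref{claim}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Separation of the vectors $h^R$}

Fix $f>0$ on $\Omega$. For $z\in\R^n$ and $d\in D_z$, define
\[
P_d^z:=\frac{\E(f\mid x_{d'}:d'\preceq_zd)}{\E(f\mid x_{d'}:d'\prec_zd)},
\qquad
h_i^z:=\sum_{d\in D_z,\ \iota(d)=i}\log P_d^z .
\]
Then $(P_d^z)$ is a kernel system at $z$. On a box $R$ we write $h^R:=(h_1^{z(R)},\dots,h_n^{z(R)})$. The product of all the $P_d^z$ telescopes, so
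\begin{equation}\label{sum}
\one\cdot h^R=\log(f/f_R)\qquad\text{on }R .
\end{equation}

\begin{defn}
A vector $\theta\in\R^n$ is \emph{generic} if $0,\theta_1,\dots,\theta_n$ are distinct. A vector $v\in\R^n$ \emph{follows} $\theta$ if, with $v_0=\theta_0=0$,
\[
\theta_i<\theta_j\ \Longrightarrow\ v_i\le v_j\qquad(0\le i,j\le n).
\]
Let $V\subset\R^n$ be a subspace that contains a generic vector. A family of boxes is \emph{$V$-admissible} if, whenever two of its members $R,R'$ meet, $z(R')-z(R)$ follows some generic vector of $V$.
\end{defn}

Let $\pi$ denote the orthogonal projection onto $V$. The constants in the next two propositions depend only on $n$ and $V$.

\begin{prop}\label{pairs}
If $\cR$ is sparse and $V$-admissible, then
\[
\sum_{R,R'\in\cR}\int_{R\cap R'}f\,e^{-|\pi(h^{R'}-h^R)|}\ls\sum_{R\in\cR}\int_Rf .
\]
\end{prop}

\begin{proof}
Whether $v$ follows $\theta$ depends on $\theta$ only through the ordering of $0,\theta_1,\dots,\theta_n$. Choose a finite set $\Theta=-\Theta$ of generic vectors of $V$, of length at most $1/4$, that represents every such ordering occurring in $V$. For $\theta\in\Theta$ put
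\[
\frac1{p_i(\theta)}:=\frac12-\theta_i,\qquad
G^{z,\theta}:=\exp\Big(\sum_{i=1}^n\frac{h_i^z}{p_i(\theta)}\Big).
\]
The exponents $p_i(\theta)$ are distinct and are ordered like the $\theta_i$. Also $p_i(-\theta)=p_i(\theta)'$, and $p_i(\theta)>2$ exactly when $\theta_i>0$. Fix $q>2$ smaller than every $p_i(\theta)$ with $\theta\in\Theta$ and $\theta_i>0$.

Define
\[
\Gamma^{z,\theta}:=\sup\big\{\|G^{z,\theta}\|_{z+(v\vee0),\,p(\theta)}:\ v\text{ follows }\theta\big\}.
\]
Relabel the types so that $\theta_1<\dots<\theta_n$, and let $j$ be the first index with $\theta_j>0$. If $v$ follows $\theta$, then $v\vee0\in\cC_j$. So Proposition \ref{maximal} gives $\E_z(\Gamma^{z,\theta})^q\ls1$. If $\theta$ has no positive coordinate, then $v\vee0=0$ and $\Gamma^{z,\theta}=1$. Hence the functions
\[
\Gamma_R:=\chi_R\max_{\theta\in\Theta}\Gamma^{z(R),\theta}
\]
satisfy $\int\Gamma_R^q\ls|R|$.

Let $R,R'\in\cR$ meet, and let $z,z'$ be their positions. Choose $\theta\in\Theta$ such that $z'-z$ follows $\theta$. Then $z-z'$ follows $-\theta$. By \eqref{sum}, and because $\theta\in V$ and $|\theta|\le1$, on $R\cap R'$ we have
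\[
\sqrt{f_Rf_{R'}}\;G^{z,\theta}G^{z',-\theta}
=f\,e^{\theta\cdot(h^{R'}-h^R)}\ge f\,e^{-|\pi(h^{R'}-h^R)|}.
\]
The box $R\cap R'$ has position
\[
z\vee z'=z+((z'-z)\vee0)=z'+((z-z')\vee0).
\]
Applying \eqref{holder} at this position, we get
\[
\int_{R\cap R'}G^{z,\theta}G^{z',-\theta}\le\int\Gamma_R\Gamma_{R'} .
\]
Thus the sum in the statement is at most $\|\sum_R\sqrt{f_R}\,\Gamma_R\|_2^2$. By Lemma \ref{sparse}(ii), this is $\ls\sum_Rf_R|R|$.
\end{proof}

\begin{prop}\label{count}
Let $\cR$ be sparse and $V$-admissible, with $f_R>1$ for all $R\in\cR$. Then
\begin{equation}\label{counting}
\sum_{R\in\cR}\int_Rf\ls\int_\Omega f\,(1+\log^+f)^m
\end{equation}
with $m=\dim V$. If in addition $\one\in V$ and $f_R\le2^n$ for all $R\in\cR$, then \eqref{counting} holds with $m=\dim V-1$.
\end{prop}

\begin{proof}
Denote the left-hand side by $S$. On $R$, the function $fe^{-h_i^R}/f_R$ is the product of the $P_d^{z(R)}$ with $\iota(d)\ne i$. Averaging over the free bits from the last to the first, we see that
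\[
\int_Rfe^{-h_i^R}=\int_Rf .
\]
Let $A_R:=\{x\in R:\ h_i^R(x)\ge-\log(2n)\text{ for all }i\}$. By Chebyshev's inequality, $\int_{A_R}f\ge\frac12\int_Rf$. With $N:=\sum_R\chi_{A_R}$, this gives $S\le2\int fN$.

Fix $x\in\Omega$. If $x\in A_R$, then the coordinates of $h^R(x)$ are bounded below, and by \eqref{sum} their sum is less than $\log f(x)$. So the points $\pi h^R(x)$ with $x\in A_R$ lie in a ball of $V$ of radius $C(1+\log^+f(x))$. Under the additional hypotheses they also lie in the slab
\[
\{y\in V:\ \log f(x)-n\log2\le\one\cdot y\le\log f(x)\},
\]
because $\one\cdot\pi h^R=\one\cdot h^R$. In either case, these $N(x)$ points can be divided into at most $W(x):=C(1+\log^+f(x))^m$ groups of diameter at most $1$. By the Cauchy--Schwarz inequality,
\[
\frac{N^2}{W}\ls\sum_{R,R'}\chi_{R\cap R'}\,e^{-|\pi(h^{R'}-h^R)|}.
\]
Proposition \ref{pairs} now yields
\[
S\le2\Big(\int fW\Big)^{1/2}\Big(\int f\,\frac{N^2}W\Big)^{1/2}\ls\Big(\int fW\Big)^{1/2}S^{1/2}.
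\]
Since $S$ is finite, \eqref{counting} follows.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
{\bf Step 1: the weak type estimate.}
Put
\[
V:=\Big\{\Big(\frac{a_i\cdot u}{a_i\cdot b}\Big)_{i=1}^n:\ u\in\R^k\Big\},\qquad
\zeta_i(t):=-\frac{a_i\cdot\log t}{a_i\cdot b}.
\]
Then $\one\in V$ and $\dim V\le k$. By Lemma \ref{transfer}, it suffices to prove \eqref{disc} with $T=V$.

If two coordinates agree on all of $V$, we merge the two types. This is allowed because all heights are distinct, and it does not change $\E_z$ for $z\in V$. After these mergers the generic vectors are dense in $V$. Every $v\in V$ follows each generic vector that is close enough to it. So every family of boxes with positions in $V$ is $V$-admissible.

We may assume that $\int f\le1$, since otherwise \eqref{disc} is trivial. Suppose that $\E_zf(x)>1$ for some $z\in V$. The function $s\mapsto\E_{z+s\one}f(x)$ is a right-continuous step function, and it equals $\int f$ for very negative $s$. At each step at most $n$ bits become fixed, so it grows by a factor of at most $2^n$. At the first $s$ where it exceeds $1$, it is therefore at most $2^n$.

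Thus the set in \eqref{disc} is covered by finitely many boxes with $z(R)\in V$ and $1<f_R\le2^n$. Select a sparse subfamily $\cR$ by Lemma \ref{sparse}(i). The second part of Proposition \ref{count} gives
\[
\Big|\Big\{\sup_{z\in V}\E_zf>1\Big\}\Big|\ls\sum_{R\in\cR}|R|\le\sum_{R\in\cR}\int_Rf\ls\int\Phi_k(f).
\]
This proves \eqref{Z}.

\medskip
{\bf Step 2: the $L^p$ estimate.}
We have $\cm_\phi f\le\alpha/2+\cm_\phi(f\chi_{\{|f|>\alpha/2\}})$. Applying \eqref{Z} and integrating in $\alpha$, we obtain, for $1<p\le2$,
\[
\|\cm_\phi f\|_p^p\ls\|f\|_p^p\int_0^1u^{p-2}\Big(1+\log\frac1u\Big)^{k-1}du\ls(p-1)^{-k}\|f\|_p^p .
\]
This implies \eqref{Lp}.

\medskip
{\bf Step 3: sharpness.}
Let $X=\R^n$, $\psi_i(s)=s$ and $f=\chi_{(-1,1)^n}$. Suppose that the $a_i$ span $\R^k$. Consider the vectors $\ell=(a_i\cdot u)_{i=1}^n$ with all $\ell_i>0$ and $\sum_i\ell_i=1$. They form a non-empty open subset of an affine space of dimension $k-1$. For each integer $m\ge1$, the dilate of this set by $m$ contains at least $cm^{k-1}$ points with mutual $\ell^\infty$ distances at least $1$.

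For each such point $\ell$, the rectangle $\prod_i(-2^{\ell_i},2^{\ell_i})$ occurs in the definition of $\cm_\phi$, and $f$ has average $2^{-m}$ on it. The corners $\prod_i(2^{\ell_i-1},2^{\ell_i})$ are disjoint and have measure $2^{m-n}$. Hence
\[
|\{\cm_\phi f\ge2^{-m}\}|\gtrsim m^{k-1}2^m ,
\]
which shows that \eqref{Z} is sharp. It also gives
\[
\|\cm_\phi f\|_p^p\gtrsim\sum_{m\ge1}m^{k-1}2^{-m(p-1)}\gtrsim(p-1)^{-k}.
\]
Since $(p-1)^{-k/p}$ is comparable to $(p-1)^{-k}$ for $1<p\le2$, the estimate \eqref{Lp} is sharp as well.
\end{proof}

\section{Proofs of Corollary \ref{poly} and Theorems \ref{cordoba} and \ref{bessel}}\label{s5}

\begin{proof}[\bf Proof of Corollary \ref{poly}]
Suppose that each $\phi_i$ has at most $L$ terms. Given $t$, let $c_it^{a_i}$ be the largest term of $\phi_i(t)$. A product of balls with radii $\phi_i(t)$ lies in the concentric product with radii $Lc_it^{a_i}$, and the two have comparable measures. So $\cm_\phi$ is dominated by a finite sum of operators with monomial radii. Theorem \ref{main} applies to each of them, with $b=(1,\dots,1)$ and $\psi_i(s)=Lc_is$. When $a_i=0$, we replace $a_i$ by $b$ and take $\psi_i$ constant.
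\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{cordoba}]
The case $k=1$ is contained in Theorem \ref{main}, so let $k\ge2$. We apply Lemma \ref{transfer} with $\zeta_i=-\log\phi_i$, taking $T$ to be the range of $\zeta$. Write $\bar z:=(z_1,\dots,z_k)$. For $z,z'\in T$,
\begin{equation}\label{mono}
\bar z\le\bar z'\ \text{ coordinatewise}\quad\Longrightarrow\quad z_n\le z_n'.
\end{equation}

Cover the set in \eqref{disc} by finitely many boxes with positions in $T$ and $f_R>1$. List them by increasing $z_n$, breaking ties by increasing $z_1+\dots+z_k$. Select $\cR$ as in Lemma \ref{sparse}(i).

Suppose that two different selected boxes meet, and let $z,z'$ be their positions. If $\bar z$ and $\bar z'$ were comparable, then by \eqref{mono} the later box would lie in the earlier one, and would not have been kept. So $v:=\bar z'-\bar z$ has both a positive and a negative coordinate. Take a generic vector of $\R^k$ close to $v$, and multiply its positive coordinates by a common positive factor so that the coordinates sum to zero. This shows that $v$ follows a generic vector of
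\[
V_0:=\{\theta\in\R^k:\ \theta_1+\dots+\theta_k=0\},\qquad\dim V_0=k-1 .
\]

Write $R=\bar R\times I_R$, where $I_R$ involves the bits of type $n$ and $\bar R$ involves the others. An earlier box $R'$ that meets $R$ satisfies $I_{R'}\supset I_R$. Hence $E_R=\bar E_R\times I_R$ with $|\bar E_R|\ge|\bar R|/2$. For each value $y$ of the bits of type $n$, the boxes $\bar R$ with $y\in I_R$ therefore form a sparse and $V_0$-admissible family in the first $k$ types.

Apply the first part of Proposition \ref{count} to $2f(\cdot,y)$ and to those $\bar R$ on which $f(\cdot,y)$ has average greater than $1/2$. Estimate the other $\bar R$ trivially, and integrate in $y$. The result is
\[
\sum_{R\in\cR}|R|\le\sum_{R\in\cR}\int_Rf\le\frac12\sum_{R\in\cR}|R|+C\int\Phi_k(f).
\]
Together with Lemma \ref{sparse}(i), this gives \eqref{disc}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{bessel}]
The Bessel Poisson kernel is non-negative, has integral $1$, and satisfies
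\[
P_s^{[\lambda_i]}(x,y)\ls\frac1{\mu_i(B(x,s+|x-y|))}\cdot\frac{s}{s+|x-y|};
\]
see \cite[Sections 2.2 and 4]{DLWY}. Decomposing each variable into dyadic annuli and using the doubling property, we obtain
\[
\cn_\phi f\ls\sum_{j\in\Z_+^n}2^{-|j|}\cm_{\phi^j}f,\qquad\phi^j:=(2^{j_1}\phi_1,\dots,2^{j_n}\phi_n),
\]
where $\Z_+=\{0,1,\dots\}$ and $|j|=j_1+\dots+j_n$.

The operators $\cm_{\phi^j}$ satisfy \eqref{Z} uniformly in $j$. Indeed, the factors $2^{j_i}$ can be absorbed into the functions $\psi_i$, into the coefficients of the polynomials, or into $t$ and $\varphi$, and our constants do not depend on these. Since $\Phi_k(\varepsilon u)\le\varepsilon\Phi_k(u)$ for $0<\varepsilon\le1$, we have, for a suitable $C$,
\[
\mu(\{\cn_\phi f>C\alpha\})\le\sum_j\mu\big(\{\cm_{\phi^j}f>2^{|j|/2}\alpha\}\big)
\ls\sum_j2^{-|j|/2}\int\Phi_k\Big(\frac{|f|}\alpha\Big)d\mu .
\]
This is the weak type estimate.

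For continuous compactly supported $g$, the convergence $u_g(t,y)\to g(x)$ follows from the properties of the kernel. For general $f$, the set where the upper limit of $|u_f(t,y)-f(x)|$ exceeds $2\alpha$ is contained in
\[
\{\cn_\phi(f-g)>\alpha\}\cup\{|f-g|>\alpha\}.
\]
This set has measure $\ls\int\Phi_k(|f-g|/\alpha)\,d\mu$, which can be made arbitrarily small by the choice of $g$. As $\alpha>0$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
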